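\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\lf}[1]{\langle\cdot,#1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vrad}{vrad}

\begin{document}
\title{\bf Subgaussian sections of isotropic convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every symmetric isotropic convex body in $\R^n$ has a central section of codimension at most $k$ on which \emph{all} linear functionals of norm one have $\psi_2$-norm at most $C\sqrt{(n/k)\ln(en/k)}$. The cross-polytope shows that this order is optimal. We deduce a strengthening of Milman's quotient of subspace theorem: some marginal of some section, of dimension at least $(1-\varepsilon)n$, has Gaussian moment growth in every direction. We also give sharp bounds for the measure of the set of subgaussian directions and for the covering numbers of the subgaussian body of an arbitrary isotropic convex body. These answer two questions of Giannopoulos, Pafis and Tziotziou.
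\end{abstract}

\section{Introduction}\label{section:1}

A linear functional on a convex body always has subexponential tails. How much Gaussian behavior can be extracted from an arbitrary body is one of the recurring questions of asymptotic convex geometry.

For a convex body $D$ in a subspace of $\R^n$, we write $\|\cdot\|_{L_p(D)}$ and $\|\cdot\|_{\psi_2(D)}$ for norms taken with respect to the uniform probability measure on $D$. Here
\[\|\xi\|_{\psi_2}=\inf\{t>0:\E e^{(\xi/t)^2}\ls2\}\approx\sup_{p\gr1}\frac{\|\xi\|_p}{\sqrt p}.\]
A unit vector $v$ is a \emph{subgaussian direction} for $D$, with constant $b$, if $\|\lf v\|_{\psi_2(D)}\ls b\|\lf v\|_{L_2(D)}$.

V.~Milman asked whether every centered convex body has one such direction with an absolute constant. After logarithmic estimates in \cite{Klartag,GPP,GPV}, Letwin and Mikulincer \cite{LM} proved that it does. They found $9n/10$ orthonormal directions in which the $p$-th moments grow like $\sqrt p$ for $1\ls p\ls n$. Giannopoulos, Pafis and Tziotziou \cite{GPT} then studied the body $\Psi_2(K)$ with support function $v\mapsto\|\lf v\|_{\psi_2(K)}$. For isotropic $K$ they obtained sharp bounds for its volume, its mean width and the volume of its projections.

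One would like to have a large subspace that consists entirely of subgaussian directions. On the body itself this is impossible. For the cross-polytope $K_1$ of volume one we have $\|\lf v\|_{\psi_2(K_1)}\approx\sqrt n\|v\|_\infty$ (see \cite{BN}), so every $d$-dimensional subspace contains a direction whose constant is at least $c\sqrt d$. The local theory of normed spaces suggests passing to a section.

\medskip
\noindent\textit{Question.} Does every symmetric isotropic convex body have a section of proportional dimension on which all linear functionals of norm one have bounded $\psi_2$-norm?
\medskip

Our main result gives an affirmative answer, with the optimal dependence on the codimension.

\begin{theorem}\label{th:main}
Let $K$ be a symmetric isotropic convex body in $\R^n$ and let $1\ls k<n/2$. There exists a subspace $E$ of codimension at most $k$ such that
\begin{equation}\label{eq:main}
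\|\lf v\|_{\psi_2(K\cap E)}\ls C\sqrt{\frac nk\ln\frac{en}k}\qquad\text{for all }v\in S^{n-1}\cap E.
\end{equation}
Moreover, $\|\lf v\|_{L_2(K\cap E)}\gr c$ for all unit vectors $v$ in a subspace of $E$ of dimension at least $n-2k$. Here $C,c>0$ are absolute constants.
\end{theorem}

The estimate is sharp. By the theorem of Garnaev and Gluskin \cite{GG}, every section of $K_1$ of codimension at most $k$ has outer radius at least $cn\min\{1,\sqrt{\ln(en/k)/k}\}$. On a symmetric convex body the $n$-th moment of a linear functional is comparable to its maximum. Hence some $v$ has $\psi_2$-norm at least $c\min\{\sqrt n,\sqrt{(n/k)\ln(en/k)}\}$ on that section. The bound $C\sqrt n$ is always available with $E=\R^n$.

The same observation shows that \eqref{eq:main} contains the optimal bound for the diameter of sections. Paouris and Pathak \cite{PP} recently obtained that bound for general bodies in Bobkov's maximal Gaussian measure position. The diameter, however, corresponds only to the moment $p=n$. For an isotropic body of diameter $C\sqrt n$, interpolation gives no more than a $\psi_2$-constant of order $n^{1/4}$. The new content of Theorem~\ref{th:main} is the control of the moments with $p$ much smaller than the codimension.

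As a consequence, the two-sided moment estimate of Letwin and Mikulincer holds on a whole subspace once we pass to a section.

\begin{theorem}\label{th:QS}
For every $\varepsilon\in(0,1)$ there is $C(\varepsilon)>0$ with the following property. If $K$ is a symmetric isotropic convex body in $\R^n$, then there exist subspaces $F\subseteq E$ with $\dim F\gr(1-\varepsilon)n$ such that
\[C(\varepsilon)^{-1}\sqrt p\ls\|\lf v\|_{L_p(K\cap E)}\ls C(\varepsilon)\sqrt p\]
for all $v\in S^{n-1}\cap F$ and all $1\ls p\ls n$.
\end{theorem}

The case $p=n$ says that $P_F(K\cap E)$ is isomorphic to a Euclidean ball. This is Milman's quotient of subspace theorem \cite{Milman}.

A recent preprint \cite{OAI} proves that a centered log-concave probability measure whose norm one linear functionals have $\psi_2$-norm at most $b$ satisfies the logarithmic Sobolev inequality with constant $Cb^2$. Together with Theorem~\ref{th:main}, it gives the following statement, which is not used elsewhere in this article.

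\begin{corollary}
If $\mu$ is the uniform probability measure on the section $K\cap E$ of Theorem~\ref{th:main}, then
\[{\rm Ent}_\mu(g^2)\ls C\,\frac nk\ln\Big(\frac{en}k\Big)\int|\nabla g|^2d\mu\]
for every smooth function $g$ on $E$.
\end{corollary}

To reach the sharp order in \eqref{eq:main} we need new information about $\Psi_2(K)$ itself. Symmetry plays no role here.

\begin{theorem}\label{th:distribution}
Let $K$ be an isotropic convex body in $\R^n$. Then
\begin{equation}\label{eq:distribution}
\sigma\big(\{v\in S^{n-1}:\|\lf v\|_{\psi_2(K)}\ls t\}\big)\gr\exp\big(-ne^{-ct^2}\big)\qquad\text{for all }t\gr C.
\end{equation}
Furthermore, for all $t\gr1$,
\begin{equation}\label{eq:covering}
w(\Psi_2(K)\cap tB_2^n)\ls C\sqrt{\ln(et)}\qquad\text{and}\qquad\ln N(\Psi_2(K),tB_2^n)\ls Cn\,\frac{\ln(et)}{t^2}.
\end{equation}
\end{theorem}

Up to the values of the constants, these are the estimates that hold for the cross-polytope. The covering estimate answers the question in \cite[\S4.1]{GPT}. Inequality \eqref{eq:distribution} answers the question in \cite[\S4.2]{GPT} for all $t$ above an absolute constant.

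Let us describe the idea behind Theorem~\ref{th:main}. We choose $E$ at random with density proportional to $\vol(K\cap E)^m$, where $m\approx k$, and sample $m$ independent points from $K\cap E$. A direction with heavy tails would make it too likely that the matrix $X$ of these points has large operator norm. By the Blaschke--Petkantschin formula, the law of $X$ is a mixture of Gaussian measures restricted to $K^m$. A covariance inequality that uses the product structure of $K^m$ shows that, with overwhelming probability, the Gaussian factor is uniformly convex in every direction. This bounds the operator norm of $X$, and so it controls all directions at once.

Section~\ref{section:2} contains the notation, the results that we quote and four elementary lemmas. The theorems are proved in Section~\ref{section:3}. In Section~\ref{section:4} we discuss what remains open.

\section{Background and auxiliary facts}\label{section:2}

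We write $|\cdot|$, $B_2^n$ and $S^{n-1}$ for the Euclidean norm, ball and sphere. The invariant probability measures on $S^{n-1}$ and on the Grassmannian $G_{n,d}$ are $\sigma$ and $\nu_{n,d}$, and $P_F$ is the orthogonal projection onto $F$. The standard Gaussian measure is $\gamma_n$, and $G$ is a standard Gaussian vector. The letters $C,c,C_1,\ldots$ stand for positive absolute constants unless we say otherwise, and $\approx$ means equivalence up to such constants. For a convex body $D$ we use the support function $h_D$, the polar $D^\circ$, the outer radius $R(D)$, the volume radius $\vrad(D)$, the mean width $w(D)=\int h_D\,d\sigma$ and the covering numbers $N(D,tB_2^n)$. Our general references are \cite{AGA,BGVV}.

\medskip
A convex body $K$ is \emph{isotropic} if it has volume one, barycenter $0$ and covariance matrix $L_K^2I$. A probability measure is isotropic if it is centered and has covariance matrix $I$. The slicing theorem of Klartag and Lehec \cite{KL} states that every log-concave probability density $\psi$ on $\R^r$ satisfies
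\begin{equation}\label{eq:slicing}
\|\psi\|_\infty^{1/r}\det(\Cov\psi)^{1/(2r)}\ls C.
\end{equation}
In particular, $L_K\approx1$. The Kannan--Lov\'asz--Simonovits conjecture is now also a theorem (see \cite{BKL,BK}): every isotropic log-concave vector $Y$ satisfies $\Var g(Y)\ls C\,\E|\nabla g(Y)|^2$. We use only the consequence
\begin{equation}\label{eq:third}
\big\|\E\langle Y,v\rangle\,Y\otimes Y\big\|_{\rm HS}\ls C|v|.
\end{equation}
Indeed, if $M$ is this matrix, then $\|M\|_{\rm HS}^2=\E\langle Y,v\rangle\langle MY,Y\rangle\ls|v|(\Var\langle MY,Y\rangle)^{1/2}\ls C|v|\|M\|_{\rm HS}$.

The centroid body $Z_p(\mu)$ has support function $\|\lf v\|_{L_p(\mu)}$, and $Z_p(D)$ refers to the uniform probability measure on $D$. For isotropic $K$ we have (see \cite{GPT})
\begin{equation}\label{eq:dyadic}
h_{\Psi_2(K)}\approx\max\{h_{Z_p(K)}/\sqrt p:\ p=2^j\ls n\},\qquad R(\Psi_2(K))\ls C_0\sqrt n.
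\end{equation}
If $\mu$ is an even isotropic log-concave measure on $\R^d$, then
\begin{equation}\label{eq:ball}
Z_d(\mu)\subseteq CD
\end{equation}
for a symmetric convex body $D$ whose uniform probability measure is isotropic. One takes for $D$ a multiple of Ball's body $K_{d+2}(\mu)$; see \cite[Sections~2.5 and~5.1]{BGVV}. The Lutwak--Zhang inequality \cite{LZ} implies that every symmetric convex body $D\subset\R^d$ satisfies
\begin{equation}\label{eq:LZ}
\vrad(Z_p(D)^\circ)\ls Cp^{-1/2}\vol_d(D)^{-1/d},\qquad1\ls p\ls d.
\end{equation}

We need three classical facts about a symmetric convex body $D\subset\R^d$; see \cite{AGA}. Let $1\ls j<d$. By the \emph{low $M^*$-estimate}, some subspace $F$ of codimension $j$ satisfies $R(D\cap F)\ls C\sqrt{d/j}\,w(D)$. By the \emph{volume ratio theorem}, if $D\supseteq B_2^d$, then a random subspace $F$ of codimension $j$ satisfies $R(D\cap F)\ls(C\vrad(D))^{d/j}$ with probability at least $1-e^{-d}$. By \emph{Sudakov's inequality}, a $t$-separated subset of $D$ has at most $\exp(Cd\,w(D)^2/t^2)$ points.

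We also use Gaussian concentration and Royen's correlation inequality \cite{Royen}, which states that $\gamma_d(A\cap B)\gr\gamma_d(A)\gamma_d(B)$ for symmetric convex sets. If $m\ls k$, the singular values of a $k\times m$ standard Gaussian matrix all lie within $\sqrt m+t$ of $\sqrt k$ with probability at least $1-2e^{-t^2/2}$.

We identify $(x_1,\ldots,x_m)\in(\R^n)^m$ with the $n\times m$ matrix $X$ that has these columns. For $m\ls n-k$ and measurable $\Phi\gr0$, the Blaschke--Petkantschin formula \cite[Section~7.2]{SW} reads
\begin{equation}\label{eq:BP}
\int_{G_{n,n-k}}\int_{E^m}\Phi(X)\,dX\,d\nu_{n,n-k}(E)=c_{n,k,m}\int_{(\R^n)^m}\Phi(X)\det(X^TX)^{-k/2}\,dX.
\end{equation}
For $m=1$ the constant can be computed from the Gaussian density. Since $\E|G|^{-2k}\ls(d-2k)^{-k}$ in $\R^d$ when $d>2k$, every measurable $g\gr0$ on $\R^d$ satisfies
\begin{equation}\label{eq:negative}
\int_{\R^d}g(x)|x|^{-2k}dx\ls\Big(\frac{2\pi}{d-2k}\Big)^k\sup_{F\in G_{d,d-2k}}\int_Fg.
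\end{equation}

\begin{lemma}\label{lem:volumes}
Let $K$ be a symmetric isotropic convex body in $\R^n$ and let $F$ have codimension $j$, where $1\ls j<n$. Then
\[c^j\ls\vol_{n-j}(K\cap F\cap C\sqrt nB_2^n)\ls\vol_{n-j}(K\cap F)\ls C^j.\]
\end{lemma}

\begin{proof}
The upper bound is \eqref{eq:slicing} for the marginal of $K$ on $F^\perp$. For the lower bound, let $g$ be the marginal on $F^\perp$ of the indicator of $K\cap2L_K\sqrt nB_2^n$. It is even and log-concave, so it is maximal at $0$. By Markov's inequality, its integral over the ball of radius $2L_K\sqrt j$ is at least $1/2$. That ball has volume at most $C^j$.
\end{proof}

\begin{lemma}\label{lem:root}
Let $g$ be an integrable log-concave function on $\R^d$ with $g(0)>0$. Then, for $s>0$,
\[\int\sqrt g\ls\frac{2^d}{\sqrt{g(0)}}\int g\qquad\text{and}\qquad\int_{\{g\ls e^{-s}g(0)\}}g\ls2^de^{-s/2}\int g.\]
\end{lemma}

\begin{proof}
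Integrate $\sqrt{g(0)g(x)}\ls g(x/2)$ to get the first inequality. The second follows, since $g\ls e^{-s/2}\sqrt{g(0)g}$ on the set in question.
\end{proof}

The next lemma handles the moments of order larger than the codimension.

\begin{lemma}\label{lem:high}
Let $K$ be a symmetric convex body of volume one in $\R^n$ and let $E$ have codimension $j<n$. For all $y\in\R^n$ and $p\gr1$,
\[\|\lf y\|_{L_p(K\cap E)}\ls2^{1+(j+1)/p}\|\lf y\|_{L_p(K)}.\]
\end{lemma}

\begin{proof}
Let $y\ne0$ and $t>0$. Put $A=\{x\in K\cap E:\langle x,y\rangle\gr t\}$ and $\alpha=\vol_{n-j}(A)/\vol_{n-j}(K\cap E)$. Put also $K^+=\{x\in K:\langle x,y\rangle\gr0\}$ and $g(z)=\vol_{n-j}(K^+\cap(E+z))$ for $z\in E^\perp$. Then $g\ls\vol_{n-j}(K\cap E)$ and $\int g=1/2$. By the Brunn--Minkowski inequality, the section of $\frac12(A+K^+)$ by $E+z/2$ has volume at least $\sqrt{\vol_{n-j}(A)g(z)}\gr\alpha g(z)$. Hence
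\[\vol_n(\{x\in K:\langle x,y\rangle\gr t/2\})\gr2^{-j-1}\alpha.\]
Multiply by $2pt^{p-1}$ and integrate over $t>0$.
\end{proof}

\begin{lemma}\label{lem:sphere}
Let $\|\cdot\|$ be a norm on $\R^d$ and let $0\ls\alpha\ls d$. If $\PP(\|G\|\ls\sqrt d)\gr e^{-\alpha}$, then $\sigma(\|v\|\ls C)\gr e^{-2\alpha}$.
\end{lemma}

\begin{proof}
Put $x=e^{-\alpha}$ and $\beta=e^{-2d}$. Choose an absolute constant $C$ with $\PP(|G|<\sqrt d/C)\ls\beta$, and let $s=\sigma(\|v\|\ls C)$. Since $|G|$ and $G/|G|$ are independent, $(1-s)(1-\beta)\ls1-x$. Thus $s\gr(x-\beta)/(1-\beta)$. This is at least $x^2$, because $x\gr\beta(1+x)$.
\end{proof}

\section{Subgaussian sections}\label{section:3}

\noindent\textbf{\S~3.1. A covariance inequality.}
We start with a product of log-concave measures coupled by a Gaussian factor. The Brascamp--Lieb inequality bounds its covariance by $\lambda^{-1}I$, where $\lambda$ is the convexity of that factor. The next lemma adds the convexity contributed by the individual factors, measured by their conditional covariances. The proof uses the $L^2$-method. Reducing to one-site conditional measures in this way goes back to Helffer and Ledoux \cite{Helffer,Ledoux}.

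\begin{lemma}\label{lem:covariance}
Let $V$ be a smooth convex function on $\R^n$, and let $W$ be a positive definite $m\times m$ matrix with smallest eigenvalue $\lambda$. Let $(x_1,\ldots,x_m)$ have density proportional to $e^{-U}$, where
\[U=\sum_iV(x_i)+\frac12\sum_{i,j}W_{ij}\langle x_i,x_j\rangle.\]
Let $\Sigma_i$ be the conditional covariance matrix of $x_i$ given $(x_j)_{j\ne i}$. Then $\Sigma_i^{-1}\succeq W_{ii}I$, and for all $v_1,\ldots,v_m\in\R^n$,
\[\Var\Big(\sum_i\langle x_i,v_i\rangle\Big)\ls\sum_i\E\Big\langle\Big(\lambda I+\tfrac12(\Sigma_i^{-1}-W_{ii}I)\Big)^{-1}v_i,v_i\Big\rangle.\]
\end{lemma}

\begin{proof}
Let $\mathcal L=\Delta-\langle\nabla U,\nabla\rangle$. The functions $\mathcal Lg$, with $g$ smooth and compactly supported, are dense among the square integrable functions of mean zero (see \cite{CFM}). Integrating by parts, we see that the variance equals
\begin{equation}\label{eq:variational}
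\sup_g\Big\{2\sum_i\E\langle v_i,\nabla_ig\rangle-\E(\mathcal Lg)^2\Big\}.
\end{equation}
Bochner's formula states that $\E(\mathcal Lg)^2=\E\|\nabla^2g\|_{\rm HS}^2+\E\langle\nabla^2U\,\nabla g,\nabla g\rangle$. We discard the off-diagonal blocks of $\nabla^2g$ and use $W\succeq\lambda I$ to get
\begin{equation}\label{eq:blocks}
\E(\mathcal Lg)^2\gr\sum_i\E\Big(\|\nabla_i^2g\|_{\rm HS}^2+\langle\nabla^2V(x_i)\nabla_ig,\nabla_ig\rangle+\lambda|\nabla_ig|^2\Big).
\end{equation}

Fix $i$ and $(x_j)_{j\ne i}$. Let $\mu_i$ be the conditional law of $x_i$, let $\mathcal L_i$ be the corresponding operator in the variable $x_i$, and put $q=W_{ii}$. The potential of $\mu_i$ has Hessian $\nabla^2V+qI$. Hence $\mu_i$ satisfies the Poincar\'e inequality with constant $1/q$, and $\Sigma_i^{-1}\succeq qI$. Set
\[a=\int\nabla_ig\,d\mu_i,\qquad\mathcal E=\int\Big(\|\nabla_i^2g\|_{\rm HS}^2+\langle\nabla^2V\,\nabla_ig,\nabla_ig\rangle\Big)d\mu_i.\]
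If $\bar x$ is the barycenter of $\mu_i$, then $\langle a,z\rangle=-\int\langle x-\bar x,z\rangle\mathcal L_ig\,d\mu_i$ for every $z$. Take $z=\Sigma_i^{-1}a$. We apply the Cauchy--Schwarz inequality, then Bochner's formula for $\mu_i$, and then the Poincar\'e inequality to the coordinates of $\nabla_ig$. This gives
\[\langle\Sigma_i^{-1}a,a\rangle\ls\int(\mathcal L_ig)^2d\mu_i=\mathcal E+q\int|\nabla_ig|^2d\mu_i\ls2\mathcal E+q|a|^2.\]
Consequently, with $T_i=\lambda I+\frac12(\Sigma_i^{-1}-qI)$,
\[2\langle v_i,a\rangle-\mathcal E-\lambda\int|\nabla_ig|^2d\mu_i\ls2\langle v_i,a\rangle-\langle T_ia,a\rangle\ls\langle T_i^{-1}v_i,v_i\rangle.\]
Take expectations, sum over $i$, and use \eqref{eq:variational} and \eqref{eq:blocks}.
\end{proof}

\medskip
\noindent\textbf{\S~3.2. Moments below the codimension.}
The following proposition is the main step. Its hypotheses are weaker than isotropy, so that we can apply it to a section. For a function $f$ and a subspace $E$, we write $\mu_E$ for the probability measure on $E$ with density proportional to $f|_E$.

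\begin{proposition}\label{prop:low}
For every $\Lambda\gr1$ there are $c_\Lambda,C_\Lambda>0$ with the following property. Let $C\ln(en)\ls k\ls c_\Lambda n$, and let $f=e^{-V}$, where $V$ is a smooth even convex function on $\R^n$. Assume that
\begin{equation}\label{eq:hyp}
\Lambda^{-k}\ls\int_{F\cap\Lambda\sqrt nB_2^n}f\ls\int_Ff\ls\Lambda^k
\end{equation}
for every subspace $F$ of codimension at most $2k$, including $F=\R^n$. Then there exists $E\in G_{n,n-k}$ such that
\[\|\lf v\|_{L_p(\mu_E)}\ls C_\Lambda\sqrt{pn/k}\]
for all $v\in S^{n-1}\cap E$ and all $1\ls p\ls k$.
\end{proposition}

\begin{proof}
In this proof, $C_1,C_2,\ldots$ and $\kappa$ depend only on $\Lambda$. We take $c_\Lambda\ls1/8$ and set $m=\lfloor k/16\rfloor\gr2$.

\smallskip
\noindent\emph{Step 1: the random model.} Choose $E\in G_{n,n-k}$ with density proportional to $(\int_Ef)^m$. Given $E$, let $x_1,\ldots,x_m$ be independent with law $\mu_E$. By \eqref{eq:BP}, the matrix $X$ with these columns has density proportional to
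\begin{equation}\label{eq:lawX}
\det(X^TX)^{-k/2}\prod_if(x_i).
\end{equation}
Let $\Gamma$ be an independent $k\times n$ standard Gaussian matrix, and define
\[H=\Gamma X(X^TX)^{-1},\qquad W=H^TH.\]
Given $X$, the $k$ rows of $H$ are independent centered Gaussian vectors with covariance $(X^TX)^{-1}$. The normalizing constant of their density cancels the determinant in \eqref{eq:lawX}. So the pair $(X,H)$ has density proportional to
\begin{equation}\label{eq:joint}
\exp\Big(-\frac12\sum_{i,j}W_{ij}\langle x_i,x_j\rangle\Big)\prod_if(x_i).
\end{equation}
In particular, given $H$, the law of $X$ is even and has the form considered in Lemma~\ref{lem:covariance}.

Let $P$ be the orthogonal projection onto the span of $x_1,\ldots,x_m$. Then $HX^T=\Gamma P$. Hence the eigenvalues of $W^{1/2}X^TXW^{1/2}$ are the squared singular values of a $k\times m$ standard Gaussian matrix. It follows that the event
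\[\Omega=\Big\{\frac k4I\preceq W^{1/2}X^TXW^{1/2}\preceq4kI\Big\}\]
has probability at least $1-2e^{-k/32}$. Let $\lambda$ be the smallest eigenvalue of $W$, and let $u$ be a corresponding unit eigenvector, chosen measurably in $H$. On $\Omega$ we have
\begin{equation}\label{eq:omega}
\lambda|Xu|^2\gr k/4\qquad\text{and}\qquad\|X\|_{\rm op}^2\ls4k/\lambda.
\end{equation}
We shall use the first inequality to bound $\lambda$ from below, and the second to bound $\|X\|_{\rm op}$.

\smallskip
\noindent\emph{Step 2: the conditional law of one column.} Fix $i$, and put $q=W_{ii}$ and $y=-q^{-1}\sum_{j\ne i}W_{ij}x_j$. By \eqref{eq:joint}, the law $\mu_i$ of $x_i$ given $H$ and $(x_j)_{j\ne i}$ has density
\[\frac{f(x)e^{-q|x-y|^2/2}}{Z(q,y)},\qquad\text{where}\quad Z(q,y)=\int f(x)e^{-q|x-y|^2/2}dx.\]
We claim that, outside an event $\mathcal B_i$ of probability at most $3e^{-k/2}$,
\begin{equation}\label{eq:claim}
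q\ls C_1k/n\qquad\text{and}\qquad Z(q,y)\gr e^{-C_2k}.
\end{equation}

To prove this, we condition only on $(x_j)_{j\ne i}$. Let $S$ be the span of these vectors and put $\rho(x)=|P_{S^\perp}x|$. By \eqref{eq:lawX}, the column $x_i$ has density proportional to $f\rho^{-k}$. The lower bound in \eqref{eq:hyp} gives $\int f\rho^{-k}\gr(\Lambda^2\sqrt n)^{-k}$. Applying \eqref{eq:negative} to the marginal of $f$ on $S^\perp$, we get $\int f\rho^{-2k}\ls(4\pi\Lambda/n)^k$. Thus, for $\eta=(4\pi e\Lambda^3)^{-1}$,
\begin{equation}\label{eq:rho}
\PP(\rho(x_i)\ls\eta\sqrt n)\ls(\eta\sqrt n)^k\,\frac{\int f\rho^{-2k}}{\int f\rho^{-k}}\ls e^{-k}.
\end{equation}

Write $\rho=\rho(x_i)$ and $P_{S^\perp}x_i=\rho\zeta$, where $|\zeta|=1$. The $i$-th column of $X(X^TX)^{-1}$ is $\zeta/\rho$. So the $i$-th column of $H$ is $\Gamma\zeta/\rho$, and $\sum_jW_{ij}x_j=P\Gamma^T\Gamma\zeta/\rho$. Therefore
\[q=\frac{|\Gamma\zeta|^2}{\rho^2},\qquad y=P_Sx_i-q^{-1/2}g,\qquad\text{where}\quad g=\frac{P_S\Gamma^T\Gamma\zeta}{|\Gamma\zeta|}.\]
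Given $X$, the variable $|\Gamma\zeta|^2$ is chi-squared with $k$ degrees of freedom, and $g$ is a standard Gaussian vector in $S$ that is independent of it. Since $\PP(|\Gamma\zeta|^2>4k)\ls e^{-k/2}$, inequality \eqref{eq:rho} gives the first part of \eqref{eq:claim} with $C_1=4/\eta^2$.

Multiplying the densities of $x_i$, of $q$ given $x_i$, and of $y$ given $(x_i,q)$, we find that $(x_i,q,y)$ has density proportional to
\[q^{(k+m-3)/2}f(x)e^{-q|x-y|^2/2}\qquad\text{on }\R^n\times(0,\infty)\times S.\]
So, given $q$, the density of $y$ on $S$ is proportional to the log-concave function $Z(q,\cdot)$. By Lemma~\ref{lem:root}, we have $Z(q,y)\gr e^{-2k}Z(q,0)$ except with probability $2^me^{-k}\ls e^{-k/2}$. Finally, \eqref{eq:hyp} gives $Z(q,0)\gr\Lambda^{-k}e^{-q\Lambda^2n/2}$. This proves the claim.

\smallskip
\noindent\emph{Step 3: few large conditional variances.} Assume \eqref{eq:claim} and let $\Sigma_i=\Cov\mu_i$. Put $r=\lceil k/32\rceil$, and let $F$ be spanned by eigenvectors for the $r$ largest eigenvalues of $\Sigma_i$. Let $\psi$ and $f_F$ be the marginals of $\mu_i$ and of $f$ on $F$. Then $\psi\ls e^{C_2k}f_F$. By \eqref{eq:hyp}, we have $f_F(0)\gr\Lambda^{-k}$ and $\int f_F\ls\Lambda^k$. Lemma~\ref{lem:root} yields
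\[1=\int\psi\ls\|\psi\|_\infty^{1/2}e^{C_2k/2}\int\sqrt{f_F}\ls\|\psi\|_\infty^{1/2}e^{C_2k/2}\,2^r\Lambda^{3k/2}.\]
Since $k\ls32r$, it follows from \eqref{eq:slicing} that $\det(\Cov\psi)^{1/r}\ls\kappa$. Hence at most $r-1<k/32$ eigenvalues of $\Sigma_i$ exceed $\kappa$.

We now choose $c_\Lambda$ so small that $C_1c_\Lambda\ls1/(2\kappa)$. Then $q\ls1/(2\kappa)$, so all but at most $k/32$ eigenvalues of $\frac12(\Sigma_i^{-1}-qI)$ are at least $1/(4\kappa)$. Define
\[\tau_i=\lambda\tr\Big(\lambda I+\tfrac12(\Sigma_i^{-1}-W_{ii}I)\Big)^{-1},\qquad\lambda_0=\frac k{128\kappa n}.\]
We always have $\tau_i\ls n$. If $\lambda\ls\lambda_0$ and $\mathcal B_i$ does not occur, then $\tau_i\ls k/32+4\kappa\lambda n\ls k/16$.

\smallskip
\noindent\emph{Step 4: the operator norm.} Condition on $H$. Apply Lemma~\ref{lem:covariance} with $v_i=u_ie_l$ and sum over the standard basis $e_1,\ldots,e_n$. Since $\E(X\mid H)=0$, on the event $\{\lambda\ls\lambda_0\}$ we obtain
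\[\lambda\,\E(|Xu|^2\mid H)\ls\sum_iu_i^2\,\E(\tau_i\mid H)\ls\frac k{16}+n\sum_i\PP(\mathcal B_i\mid H).\]
By the first inequality in \eqref{eq:omega},
\[\PP(\lambda\ls\lambda_0)\ls\PP(\Omega^c)+\frac4k\,\E\big(\mathbf 1_{\{\lambda\ls\lambda_0\}}\lambda|Xu|^2\big)\ls2e^{-k/32}+\frac14\PP(\lambda\ls\lambda_0)+ne^{-k/2}.\]
Since $k\gr C\ln(en)$, this gives $\PP(\lambda\ls\lambda_0)+\PP(\Omega^c)\ls e^{-k/64}$. By the second inequality in \eqref{eq:omega}, $\PP(\|X\|_{\rm op}>C_3\sqrt n)\ls e^{-k/64}$, where $C_3^2=512\kappa$. Hence there exists $E\in G_{n,n-k}$ such that
\begin{equation}\label{eq:opnorm}
\mu_E^{\otimes m}\big(\|X\|_{\rm op}>C_3\sqrt n\big)\ls e^{-k/64}.
\end{equation}

\smallskip
\noindent\emph{Step 5: moments.} Fix this $E$, a unit vector $v\in E$ and $1\ls p\ls k$. Put $l=\lceil m/p\rceil$ and $t=C_3\sqrt{n/l}$. Then $l\ls\min\{m,2k/p\}$ and $t\ls C_3\sqrt{pn/m}$. If $|\langle x_j,v\rangle|>t$ for $j=1,\ldots,l$, then $\|X\|_{\rm op}>C_3\sqrt n$. By independence and \eqref{eq:opnorm},
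\[\mu_E(|\lf v|>t)\ls e^{-k/(64l)}\ls e^{-p/128}.\]
Since $\mu_E$ is even and log-concave, the function $s\mapsto\mu_E(|\lf v|>s)$ is log-concave on $[0,\infty)$, and it equals $1$ at $0$. Thus $\mu_E(|\lf v|>st)\ls e^{-sp/128}$ for all $s\gr1$. Integrating, we get $\|\lf v\|_{L_p(\mu_E)}\ls Ct$.
\end{proof}

\medskip
\noindent\textbf{\S~3.3. Distribution of the $\psi_2$-norm.}
We turn to Theorem~\ref{th:distribution}. The first three steps of the next proof adapt to the isotropic position the argument of Paouris and Pathak \cite{PP}, who combine a martingale adapted to the polar body with a count of exceptional eigenvalues. The comparison with Brownian motion originates in \cite{EL}, and the mean width estimate in the isotropic position is due to Bizeul \cite{Bizeul}.

\begin{proposition}\label{prop:polar}
Let $D\subset\R^d$ be a symmetric convex body whose uniform probability measure is isotropic. For all $t\gr C$,
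\[\sigma\big(h_D\ls t\sqrt d\big)\gr\exp\big(-de^{-ct^2}\big).\]
\end{proposition}

\begin{proof}
\emph{Step 1: localization.} We use Eldan's process \cite{Eldan}. Let $\varphi_s$ be the probability density proportional to $\mathbf 1_D(x)\exp(\langle\theta_s,x\rangle-\frac12\langle Q_sx,x\rangle)$, with barycenter $a_s$ and covariance $A_s$. Here $\theta_0=0$, $Q_0=0$, and
\[d\theta_s=A_s^{-1/2}dB_s+A_s^{-1}a_s\,ds,\qquad dQ_s=A_s^{-1}ds,\]
where $B$ is a standard Brownian motion. The process exists for all times and satisfies
\[da_s=A_s^{1/2}dB_s,\qquad dA_s=A_s^{1/2}\Big(\sum_lM_l\,dB_s^l\Big)A_s^{1/2}-A_s\,ds.\]
In this formula $M_l=\E\,Y_l\,Y\otimes Y$, where $Y$ is the image of $\varphi_s$ under $x\mapsto A_s^{-1/2}(x-a_s)$. By \eqref{eq:third}, $\sum_lM_l^2\preceq CI$.

Let $p\gr2$ be an integer and let $r=\pm p$. In an eigenbasis of $A_s$, with eigenvalues $\alpha_i$, It\^o's formula shows that the drift of $\tr A_s^r$ is
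\[-r\tr A_s^r+\frac12\sum_{i,j}r\alpha_i\alpha_j\frac{\alpha_i^{r-1}-\alpha_j^{r-1}}{\alpha_i-\alpha_j}\sum_l(M_l)_{ij}^2.\]
Expanding the quotient as a geometric sum, we see that the coefficient of $\sum_l(M_l)_{ij}^2$ is at most $p^2(\alpha_i^r+\alpha_j^r)$. So the drift is at most $C_1p^2\tr A_s^r$. By stopping and Fatou's lemma, $\E\tr A_s^{\pm p}\ls de^{C_1p^2s}$. Since $Q_s/s$ is an average of the matrices $A_{s'}^{-1}$, $s'\ls s$, convexity gives the same bound for $\E\tr(Q_s/s)^p$.

Let $N_s$ be the number of eigenvalues of $A_s$ above $2$ plus the number of eigenvalues of $Q_s$ above $2s$. Put $T=c_1/p$, where $c_1=\min\{1/8,C_1^{-1}\ln(4/3)\}$. Then
\begin{equation}\label{eq:count}
\E N_s\ls\delta^2:=2d(2/3)^p,\qquad0<s\ls T.
\end{equation}

\smallskip
\noindent\emph{Step 2: the polar martingale.} Put $b_s=\theta_s-Q_sa_s$. Then $db_s=R_s\,dB_s$, with $R_s=A_s^{-1/2}-Q_sA_s^{1/2}$. By Step~1 this is a square integrable martingale. Let $z$ lie in the spectral subspace $\{A_s\ls2\}$, and suppose that $A_s^{1/2}z$ lies in the spectral subspace $\{Q_s\ls2s\}$. For $s\ls T\ls1/16$ we get
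\[|R_sz|\gr(2^{-1/2}-2\sqrt2s)|z|\gr|z|/2.\]
Such vectors $z$ form a subspace of codimension at most $N_s$. Hence $R_s$ has at most $N_s$ singular values below $1/2$.

For $z\in D$, the divergence theorem and the convexity of $D$ give $\int_D{\rm div}((x-z)\varphi_s(x))\,dx\gr0$. This means that $\langle z,b_s\rangle\ls d+\langle a_s,b_s\rangle-\tr(Q_sA_s)$. Also, $\E\langle a_T,b_T\rangle=\E\int_0^T(d-\tr(Q_sA_s))\,ds\ls d$. Therefore
\begin{equation}\label{eq:support}
\E h_D(b_T)\ls2d.
\end{equation}

\smallskip
\noindent\emph{Step 3: comparison with a Gaussian vector.} Let $\Pi_s$ be the spectral projection of $R_sR_s^T$ for $[0,1/4)$, and let $B'$ be an independent Brownian motion. The martingale $\tilde b_s=b_s+\frac12\int_0^s\Pi\,dB'$ satisfies $d[\tilde b]_s\succeq\frac14I\,ds$. For any norm, It\^o's formula applied to the convex functions $x\mapsto\E\|x+\frac12\sqrt{T-s}\,G\|$ shows that $\frac12\sqrt T\,\E\|G\|\ls\E\|\tilde b_T\|$. We use the norm
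\[\|x\|=\inf\Big\{\frac{h_D(y)}{d\sqrt p}+\frac{|z|}\delta:\ x=y+z\Big\}.\]
By \eqref{eq:count} and \eqref{eq:support}, $\E\|G\|\ls4c_1^{-1/2}+1$. Put $L=dD^\circ$. By Markov's inequality, $\dist(G,C_2\sqrt pL)\ls C_2\delta$ with probability at least $1/2$.

The standard inclusion $D\subseteq2dB_2^d$ (see \cite[Section~3.2]{BGVV}) gives $L\supseteq\frac12B_2^d$. Hence
\[\dist(G,(C_2+2)\sqrt pL)\ls C_2\delta+\big(\dist(G,C_2\sqrt pL)-C_2\delta-\sqrt p\big)_+.\]
By Gaussian concentration, the second moment of the last term is at most $2e^{-p/2}$. Since $p\gr2$ was arbitrary,
\begin{equation}\label{eq:distance}
\E\dist(G,tL)^2\ls Cde^{-ct^2},\qquad t\gr C.
\end{equation}

\smallskip
\noindent\emph{Step 4: from distance to measure.} Let $G_1,G_2,\ldots$ be independent standard Gaussian vectors. Let $G_j-z_j$ be the point of $jtL$ nearest to $G_j$. Put $z_0=0$ and $G_j'=G_j-\sqrt2z_{j-1}$. Then
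\[\xi:=\sum_{j\gr1}2^{-j/2}G_j'=\sum_{j\gr1}2^{-j/2}(G_j-z_j)\in C_3tL,\qquad\text{where}\quad C_3=\sum_{j\gr1}j2^{-j/2}.\]
The vectors $G_1',\ldots,G_{j-1}'$ determine $G_1,\ldots,G_{j-1}$. Given them, $G_j'$ is Gaussian with covariance $I$ and mean $-\sqrt2z_{j-1}$. By the chain rule, the relative entropy of the sequence $(G_j')$ with respect to $(G_j)$ is $\sum_j\E|z_j|^2$. Since $\sum_j2^{-j/2}G_j$ is standard Gaussian, the relative entropy of $\xi$ with respect to $\gamma_d$ is no larger. As $\xi$ takes its values in $C_3tL$, we obtain from \eqref{eq:distance} that
\[-\ln\gamma_d(C_3tL)\ls\sum_{j\gr1}\E\dist(G,jtL)^2\ls C_4de^{-ct^2}.\]
Lemma~\ref{lem:sphere} completes the proof, after an adjustment of the constants.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:distribution}$]
We pass to the centroid bodies through random marginals, as in \cite{GPT}, and we combine the scales by the correlation inequality, as in \cite{LM}.

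Let $Y,Y'$ be independent and uniform in $K$, and let $\mu$ be the law of $(Y-Y')/(\sqrt2L_K)$. This measure is even, isotropic and log-concave, and $Z_p(K)\subseteq CZ_p(\mu)$ by Jensen's inequality. Let $p\ls n$ be a positive integer and let $F\in G_{n,p}$. We apply \eqref{eq:ball} and Proposition~\ref{prop:polar} to the marginal of $\mu$ on $F$, and then average over $F$. This gives
\[\sigma\big(h_{Z_p(K)}\ls t\sqrt p\big)\gr\exp(-pe^{-ct^2}),\qquad t\gr C.\]
Since $\PP(|G|\ls2\sqrt n)\gr1-e^{-n/2}\gr\exp(-2e^{-n/2})$, we get
\[\gamma_n\big(h_{Z_p(K)}\ls2t\sqrt{pn}\big)\gr\exp(-pe^{-ct^2}-2e^{-n/2}).\]
Write $\Psi=\Psi_2(K)$. By \eqref{eq:dyadic} and the correlation inequality,
\begin{equation}\label{eq:gaussian}
\gamma_n\big(h_\Psi\ls C_1t\sqrt n\big)\gr\exp\big(-2ne^{-ct^2}-2ne^{-n/2}\big),\qquad t\gr C.
\end{equation}
If $t\ls C_0\sqrt n$, then $e^{-n/2}\ls e^{-c't^2}$, and Lemma~\ref{lem:sphere} gives \eqref{eq:distribution} after a change of constants. If $t>C_0\sqrt n$, then \eqref{eq:distribution} is trivial by \eqref{eq:dyadic}.

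Let $L$ be the set in \eqref{eq:gaussian}. Gaussian concentration gives $\E\dist(G,L)\ls\sqrt{2\ln(1/\gamma_n(L))}$. So, for $r\gr1$,
\[\E h_{\Psi\cap rB_2^n}(G)\ls C_1t\sqrt n+r\,\E\dist(G,L)\ls C_1t\sqrt n+2r\sqrt{ne^{-ct^2}+1}.\]
For $r\ls C_0\sqrt n$, the choice $t=C\sqrt{\ln(er)}$ yields $w(\Psi\cap rB_2^n)\ls C\sqrt{\ln(er)}$. For larger $r$ the set $\Psi\cap rB_2^n$ no longer changes.

Finally, let $\mathcal N(r)$ be the least number of balls of radius $r$ with centers in $\Psi$ that cover $\Psi$. If $x\in\Psi$, then $\Psi\cap(x+2rB_2^n)\subseteq x+2(\Psi\cap rB_2^n)$. Sudakov's inequality therefore gives
\[\ln\mathcal N(r)\ls\ln\mathcal N(2r)+Cn\ln(er)/r^2.\]
Summing over $r=2^jt$, $j\gr0$, we obtain the covering estimate.
\end{proof}

\medskip
\noindent\textbf{\S~3.4. Proofs of the section theorems.}
We cut twice. The first cut controls the high moments and the second controls the low ones.

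\begin{proof}[Proof of Theorem~$\ref{th:main}$]
Put $\beta=\sqrt{(n/k)\ln(en/k)}$ and $\ell=\lfloor c_0k\rfloor$, where $c_0\ls1/4$ is a small absolute constant chosen below. If $\ell<C\ln(en)$, then $\beta\gr c\sqrt n$, and \eqref{eq:main} holds with $E=\R^n$ by \eqref{eq:dyadic}. So assume that $\ell\gr C\ln(en)$.

Apply the low $M^*$-estimate and \eqref{eq:covering} to $\Psi_2(K)\cap rB_2^n$, where $r=C_1\beta$. If $C_1$ is large enough in terms of $c_0$, then $C\sqrt{(n/\ell)\ln(er)}<r$. We obtain a subspace $E_1$ of codimension $\ell$ with
\begin{equation}\label{eq:first-cut}
\Psi_2(K)\cap E_1\subseteq C_1\beta B_2^n.
\end{equation}

Next we replace $\mathbf 1_K$ by a smooth function. Let $(y_j)$ be dense in $K^\circ$. Let $\chi\gr0$ be a smooth even convex function on $\R$ that vanishes exactly on $[-1,1]$ and has bounded derivatives of every positive order. Then $\phi(x)=\sum_j2^{-j}\chi(\langle x,y_j\rangle)$ is smooth, even and convex, and it vanishes exactly on $K$. As $s\to\infty$, the functions $e^{-s\phi}$ decrease to $\mathbf 1_K$. By Dini's theorem, applied to the radial integrals, the function $f=e^{-s\phi}$ with $s$ large satisfies
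\begin{equation}\label{eq:smooth}
f\gr\mathbf 1_K\qquad\text{and}\qquad\int_Ff\ls2\vol(K\cap F)\quad\text{for every subspace }F\ne\{0\}.
\end{equation}

A subspace of codimension at most $2\ell$ in $E_1$ has codimension between $\ell$ and $3\ell$ in $\R^n$. By Lemma~\ref{lem:volumes}, the function $f|_{E_1}$ satisfies \eqref{eq:hyp} with $\ell$ in place of $k$, and with an absolute constant $\Lambda$ that does not depend on $c_0$. We take $c_0\ls c_\Lambda$. Then Proposition~\ref{prop:low} and \eqref{eq:smooth} give a subspace $E\subseteq E_1$, of codimension $2\ell\ls k$ in $\R^n$, such that
\[\|\lf v\|_{L_p(K\cap E)}\ls C\sqrt{pn/\ell}\ls C'\beta\sqrt p,\qquad v\in S^{n-1}\cap E,\quad1\ls p\ls\ell.\]

Now let $p\gr\ell$ and $v\in S^{n-1}\cap E$. By \eqref{eq:first-cut} and the Hahn--Banach theorem, there is $y\in\R^n$ with $P_Ey=v$ and $h_{\Psi_2(K)}(y)\ls C_1\beta$. Lemma~\ref{lem:high} gives
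\[\|\lf v\|_{L_p(K\cap E)}=\|\lf y\|_{L_p(K\cap E)}\ls16\|\lf y\|_{L_p(K)}\ls C\beta\sqrt p.\]
This proves \eqref{eq:main}.

The last assertion holds for every $E$ of codimension at most $k$. Let $F_0\subseteq E$ be spanned by eigenvectors for the $k$ smallest eigenvalues of the covariance matrix of $K\cap E$. Let $\eta^2$ be the largest of these eigenvalues, and put $F=E\cap F_0^\perp$. By Lemma~\ref{lem:volumes}, the marginal on $F_0$ of the uniform probability measure on $K\cap E$ has density at most $\vol(K\cap F)/\vol(K\cap E)\ls C^k$. It gives mass at least $3/4$ to the ball of radius $2\eta\sqrt k$, whose volume is at most $(C\eta)^k$. Hence $\eta\gr c$, and so $\|\lf v\|_{L_2(K\cap E)}\gr c$ for all unit vectors $v\in F$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:QS}$]
If $\varepsilon n<2$, then $n$ is bounded in terms of $\varepsilon$ and we take $F=E=\R^n$. Otherwise, apply Theorem~\ref{th:main} with $k=\lfloor\varepsilon n/2\rfloor\gr\varepsilon n/4$, and put $d=\dim E\gr n/2$. For some $b=b(\varepsilon)$ we have $Z_p(K\cap E)\subseteq b\sqrt pB_2^n$ for all $p\gr1$. This is the upper estimate.

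For $p=1,\ldots,d$, let $D_p=b\sqrt p\,Z_p(K\cap E)^\circ$, where the polar is taken in $E$. This body contains the unit ball of $E$. By Lemma~\ref{lem:volumes} and \eqref{eq:LZ}, we have $\vrad(D_p)\ls Cb$. Since $de^{-d}<1$, the volume ratio theorem gives a single subspace $F$, of codimension $k$ in $E$, such that $R(D_p\cap F)\ls(Cb)^{4/\varepsilon}$ for all these $p$. This is the lower estimate for integers $p\ls d$. The remaining values $p\ls n$ follow from the monotonicity of moments. Finally, $\dim F\gr n-2k\gr(1-\varepsilon)n$.
\end{proof}

\section{Further remarks and questions}\label{section:4}

\noindent\textbf{\S~4.1. Sections of proportional dimension.}
Stochastic localization and \eqref{eq:third} enter Theorem~\ref{th:main} only through the sharp dependence on $n/k$. Combining Proposition~\ref{prop:low} with the inclusion $Z_p\subseteq C(p/k)Z_k$ for $p\gr k$, we already get \eqref{eq:main} with the bound $Cn/k$. So the only recent result needed for Theorem~\ref{th:QS} is the slicing theorem.

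\medskip
\noindent\textbf{\S~4.2. Random sections.}
The subspace in Proposition~\ref{prop:low} is sampled with a density proportional to a high power of the volume of the section. This law can be far from the Haar measure. We have not shown that \eqref{eq:main} holds for a Haar distributed subspace, and we leave this as a question.

\medskip
\noindent\textbf{\S~4.3. Directions of small variance.}
The bound \eqref{eq:main} holds in all directions of $E$. The lower bound for the variance is proved only on a subspace of small codimension. It would be interesting to know whether every symmetric convex body has a section of proportional dimension that is a $\psi_2$-body, meaning that the $\psi_2$-norm and the $L_2$-norm are equivalent in every direction.

\medskip
\noindent\textbf{\S~4.4. Non-symmetric bodies.}
The essential use of symmetry is the identity $\E(X\mid H)=0$ in Step~4 of the proof of Proposition~\ref{prop:low}. Lemma~\ref{lem:covariance} does not require it. To extend Theorem~\ref{th:main} to affine sections of arbitrary convex bodies by this method, one would need an estimate for the conditional mean.

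\noindent{\footnotesize\textbf{Keywords:} sections of convex bodies; isotropic position; $\psi_2$-norm; quotient of subspace theorem; covering numbers.}

\smallskip
\noindent{\footnotesize\textbf{2020 MSC:} Primary 52A23; Secondary 46B06, 52A22, 60E15.}

\end{document}
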